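\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue,linktocpage]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ol}{\overline}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{question*}{Question}

\title{Compactified links and Pontryagin spheres}
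\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Pontryagin sphere arises as the boundary at infinity of negatively curved $3$-pseudomanifolds, as the $2$-sphere does for $3$-manifolds. We show that the analogue of Cannon's conjecture for this boundary is false: there is a hyperbolic group with Pontryagin sphere boundary none of whose finite-index subgroups acts properly on a contractible $3$-pseudomanifold. We deduce this from a classification. The quasiconvex subgroups of infinite index in hyperbolic groups with Pontryagin sphere boundary are exactly the hyperbolic groups whose boundary has dimension at most $1$, and each of these occurs as a retract. The proof uses spaces whose links are open surfaces, together with a recognition theorem for inverse limits of compactifications of such surfaces.
\end{abstract}

\maketitle
\tableofcontents

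\section{Introduction}

The boundary of a hyperbolic group often dictates what kind of space the group acts on. By Bartels, L\"uck and Weinberger \cite{BLW10}, a torsion-free hyperbolic group whose boundary is a sphere of dimension at least $5$ is the fundamental group of a closed aspherical manifold. Cannon's conjecture, a proof of which was recently announced in \cite{OAI26a}, says that a hyperbolic group with boundary $S^2$ acts geometrically on $\Hy^3$.

Suppose now that a closed negatively curved $3$-manifold is allowed isolated singular points whose links are orientable surfaces of positive genus. Every singular point of the universal cover then contributes its link as a connected summand at infinity, and $S^2$ is replaced by the \emph{Pontryagin sphere} $\Pi$. This is Jakobsche's tree of tori \cite{Jak91}, the inverse limit of the closed oriented surfaces obtained by adding ever smaller handles everywhere. We study the converse.

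\begin{question*}
Let $G$ be a hyperbolic group with $\partial G\cong\Pi$. Is $G$ virtually the fundamental group of a closed aspherical $3$-pseudomanifold? Does it at least act geometrically on a contractible one, up to finite index?
\end{question*}

This is the literal analogue of Cannon's conjecture.\footnote{We have not seen it put forward as a conjecture. It is the part of the analogy that is left open by Manning and Ruffoni \cite{MR26}, whose work we recall below.} Since our answer is negative, we adopt a generous definition. A \emph{$3$-pseudomanifold} is a locally finite simplicial complex which is the union of its $3$-simplices, in which every $2$-simplex lies in at most two $3$-simplices, and in which any two $3$-simplices are joined by a gallery. Boundary and non-isolated singularities are allowed.

\subsection{Main results}

We first recall what is known.

The Pontryagin sphere is the boundary of the right-angled Coxeter groups whose nerves are closed orientable surfaces of positive genus (Dranishnikov \cite{Dra99}, Fischer \cite{Fis03}). \'Swi\k{a}tkowski \cite{Swi20} identified the boundaries of polyhedral CAT$(0)$ pseudomanifolds with manifold links and coarsely dense singular set. This covers the examples given by Charney--Davis hyperbolisation. Douba, Lee, Marquis and Ruffoni \cite{DLMR25} realised $\Pi$ as a convex cocompact limit set in $\partial\Hy^4$.

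Cannon's conjecture is equivalent to the statement that hyperbolic groups with boundary $S^2$ are cubulable. Manning and Ruffoni \cite{MR26} disproved the corresponding statement for $\Pi$ by embedding a particular family of $2$-complexes with property (T) into negatively curved $3$-pseudomanifolds. Jankiewicz and Schreve \cite{JS26} showed that every finite aspherical $2$-complex is a retract of a closed aspherical $3$-pseudomanifold, without control on the geometry or the boundary. Embeddings with such control were found for a class of right-angled Coxeter groups by Cashen, Dani, Schreve and Stark \cite{CDSS25}.

In all of these works the group comes with a pseudomanifold, and this is how its boundary is recognised. We construct groups without one, and thereby determine which subgroups can occur.

\begin{theorem*}[\ref{thm:main}]
A hyperbolic group $H$ is a quasiconvex subgroup of infinite index in a hyperbolic group $G$ with $\partial G\cong\Pi$ if and only if $\dim\partial H\leq1$. In that case $G$ can be chosen so that it retracts onto $H$, so that $H$ acts faithfully on $\partial G$, and so that $G$ is torsion-free if $H$ is.
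\end{theorem*}

The group $G$ acts on a negatively curved space which is a $3$-manifold away from isolated cone points. The stabiliser of a cone point is $H$. Its link is the boundary $S$ of a thickened Cayley graph of $H$, so it is an \emph{open} surface when $H$ is infinite. The construction combines Davis' reflection trick \cite{Dav08} with cone metrics as in Mosher--Sageev \cite{MS97}, Fujiwara--Manning \cite{FM10} and Kelln--Manning \cite{KM25}. At infinity, each cone point contributes the compactified link $S\cup\partial H$ as a connected summand, in the spirit of Dahmani \cite{Dah03}.

The main observation is that if $\dim\partial H\leq1$, then $S\cup\partial H$ can still be cut into small pieces along finitely many circles. These circles may meet $\partial H$ in Cantor sets. We call spaces with this property \emph{compactified surfaces}, and show that in the limit they cannot be told apart from closed surfaces.

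\begin{theorem*}[\ref{thm:recognition}]
The inverse limit of a dense sequence of pinches between compactified surfaces is homeomorphic to $\Pi$.
\end{theorem*}

For closed surfaces this is contained in Jakobsche's uniqueness theorem. Other characterisations of $\Pi$ are given in \cite{MRS92,DT19}. Our proof is a back-and-forth argument with subdivisions, like Whyburn's for the Sierpi\'nski carpet \cite{Why58}.

\subsection{Counterexamples}

An element of order $3$ acting on a contractible $3$-pseudomanifold has a small centraliser, by Smith theory. Theorem~\ref{thm:main} shows that the boundary imposes no such restriction.

\begin{corollary*}[\ref{cor:first}]
There is a hyperbolic group with boundary $\Pi$ which admits no proper action by homeomorphisms on a contractible $3$-pseudomanifold.
\end{corollary*}

The next two statements also use a $2$-dimensional hyperbolic group which is not sofic, and hence not residually finite. Such a group is constructed in a preprint of Sandhu and Thom \cite{ST26}, building on \cite{OAI26b}. Nothing else in this paper depends on it.

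\begin{corollary*}[\ref{cor:virtual}]
There is a hyperbolic group with boundary $\Pi$ no finite-index subgroup of which admits a proper action by homeomorphisms on a contractible $3$-pseudomanifold. It is not virtually the fundamental group of any aspherical $3$-pseudomanifold.
\end{corollary*}

\begin{corollary*}[\ref{cor:sofic}]
There is a torsion-free hyperbolic group with boundary $\Pi$ which is not sofic.
\end{corollary*}

\begin{remark}
Corollary~\ref{cor:virtual} answers both parts of the Question, but its proof uses torsion. We do not settle the Question restricted to torsion-free groups. We show in Corollary~\ref{cor:EG} that if all of these were fundamental groups of closed aspherical $3$-pseudomanifolds, then the Eilenberg--Ganea conjecture would hold for hyperbolic groups.\footnote{A finitely generated counterexample to that conjecture was announced in \cite{OAI26c}.}
\end{remark}

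\subsubsection*{Conventions}
Surfaces have no boundary unless we say otherwise. An oriented surface is \emph{non-planar} if it contains two circles which cross exactly once. We use without comment that properly embedded graphs in surfaces are locally flat and can be put in general position (see \cite{Eps66}). Dimension means covering dimension. For a hyperbolic group $H$, Bestvina and Mess \cite[Corollaries 1.3, 1.4]{BM91} identify $H^{n+1}(H;\Z H)$ with the reduced \v{C}ech cohomology of $\partial H$ in degree $n$, and show that $\dim\partial H$ is the largest $n$ for which this group is non-zero.

\section{Compactified surfaces and tame graphs}

Let $X$ be a compact metric space, let $S\subseteq X$ be a dense open subset which is a connected oriented surface, and write $Z=X\sm S$. In this section we single out those curves in $X$ which behave like curves in a surface although they may meet $Z$.

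At each of its interior points in $S$, an oriented arc or circle divides a small disc into two halves. We call these its \emph{left} and \emph{right germs} at that point.

\begin{definition}
An oriented circle $\gamma\subset X$, or an oriented arc with endpoints in $S$, is \emph{tame} if $\gamma\cap Z$ is totally disconnected and the following hold at every $z\in\gamma\cap Z$.
\begin{enumerate}
\item[(T1)] For some open neighbourhood $U$ of $z$, there is a locally constant function $(U\cap S)\sm\gamma\to\{0,1\}$ which is $1$ on the left germs and $0$ on the right germs at the points of $U$.
\item[(T2)] For every open neighbourhood $U$ of $z$, the left germs at all points sufficiently close to $z$ lie in a single component of $(U\cap S)\sm\gamma$, and likewise for the right germs.
\end{enumerate}
A \emph{cut} $(J,\lambda)$ consists of a finite union $J$ of disjoint tame circles and a locally constant function $\lambda\colon S\sm J\to\{0,1\}$ which takes different values on the two germs at every point of $J\cap S$.
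\end{definition}

Tameness is a local condition at the points of $Z$ and does not depend on orientations. If $\gamma$ is tame, then $\gamma\cap S$ is dense in $\gamma$.

\begin{definition}
We call $X$ a \emph{compactified surface}, with \emph{surface part} $S$, if it satisfies the following conditions.
\begin{enumerate}
\item[(C1)] For every open neighbourhood $U$ of a point $z\in Z$, all points of $S$ sufficiently close to $z$ lie in a single component of $U\cap S$.
\item[(C2)] Let $K,C\subseteq Z$ be compact, with $C$ totally disconnected, and let $U\supseteq K$ be open in $X$. Then there is a cut $(J,\lambda)$ such that $J$ misses $K\cup C$, such that $\lambda=1$ near $K$, and such that the closure of $\lambda^{-1}(1)$ lies in $U$.
\end{enumerate}
\end{definition}

Let $X$ be a compactified surface for the rest of this section.

\begin{definition}
A \emph{tame graph} is a finite connected graph $\Theta\subset X$, with at least one edge, whose vertices lie in $S$ and whose edges are tame. Its \emph{faces} are the components of $S\sm\Theta$. A \emph{side} of an edge is the set of all its left germs or of all its right germs. The orientation of $S$ orders the edges at each vertex cyclically, and consecutive edges enclose a \emph{corner}. A \emph{leaf} is a vertex of valence $1$.
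\end{definition}

\begin{lemma}\label{lem:faces}
Let $\Theta$ be a tame graph.
\begin{enumerate}
\item Every side lies in a single face, and every face contains a side.
\item Every point of $X\sm\Theta$ lies in the closure of exactly one face.
\item For a face $F$, the set $\ol F\cap\Theta$ is the union of the edges with a side in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near an interior point of an edge $\gamma$, all left germs lie in the same face. This is clear at points of $S$. At points of $Z$ it follows from (T2), with $U$ disjoint from the other edges. Since $\gamma$ is connected and $\gamma\cap S$ is dense in it, the whole left side lies in one face, and similarly for the right side. Since $S$ is connected, every face has a frontier point in $\Theta\cap S$, so it contains a germ. This proves (1).

There are thus finitely many faces, and their union is dense, so their closures cover $X$. Uniqueness in (2) follows from (C1).

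For (3), only points $z\in\ol F\cap\gamma\cap Z$ require an argument. By (C1), a point of $F$ close to $z$ is joined to $\gamma$ by a path in $S$ which misses the other edges. The first point of $\gamma$ on this path has a germ in $F$.
\end{proof}

If $J$ is a finite union of disjoint tame circles missing $\Theta\cap Z$, then $J\cap\Theta$ is a compact subset of $S$. A small homeomorphism with compact support in $S$ therefore moves $J$ into \emph{general position}, so that it crosses $\Theta$ in finitely many points, none of them vertices.

\begin{lemma}\label{lem:fine}
For every $\delta>0$, every tame graph $\Theta$ is contained in a tame graph whose faces have diameter less than $\delta$.
\end{lemma}
\begin{proof}
Cover $Z$ by compact subsets $K_1,\dots,K_m$ of diameter less than $\delta/2$. Using (C2), choose cuts $(J_i,\lambda_i)$ one after another such that $\lambda_i=1$ near $K_i$, such that $\lambda_i^{-1}(1)$ has diameter less than $\delta$, and such that $J_i$ misses the totally disconnected compact set
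\[
(\Theta\cup J_1\cup\dots\cup J_{i-1})\cap Z.
\]
Put each $J_i$ in general position with respect to the curves before it.

The sets $\lambda_i^{-1}(1)$ cover $S$ outside a compact subset. Cover the latter by the interiors of finitely many discs of diameter less than $\delta$, with boundaries in general position. The union of $\Theta$, the $J_i$ and these boundaries is a finite graph with tame edges. Make it connected by adding arcs in $S$. Each of its faces lies in some $\lambda_i^{-1}(1)$ or in one of the discs.
\end{proof}

In a closed surface, a face can be divided by an arc running parallel to its boundary. Here such an arc would run into $\Theta\cap Z$, so we need a substitute.

\begin{lemma}\label{lem:divide}
Let $F$ be a face of a tame graph $\Theta$, and let $p\neq q$ be leaves whose corners lie in $F$. Label the sides in $F$ by $0$ and $1$, so that the two sides at a corner have different labels exactly when the corner is at $p$ or $q$. Then there is a tame arc from $p$ to $q$, meeting $\Theta$ only in its endpoints, which divides $F$ into two faces. One of them contains the sides labelled $0$ and the other contains the sides labelled $1$.
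\end{lemma}
\begin{proof}
The set $C=\Theta\cap Z$ is compact and totally disconnected. It is therefore covered by finitely many disjoint open sets, each of which meets only one edge and carries a function as in (T1). Let $U$ be their union. These functions yield a locally constant $\nu\colon U\cap F\to\{0,1\}$ which agrees with the labels on all germs at points of $U$.

Apply (C2) with $K=C$ and this $U$, and put the resulting cut $(J,\lambda)$ in general position. Define $\mu\colon F\sm J\to\{0,1\}$ to be $\lambda\nu$ on $U$ and $0$ elsewhere. It is locally constant and agrees with the labels near $C$. By (C1), each component of $J\sm\Theta$ has its surface part in a single face, and if that face is $F$, then $\nu$ is constant along it. Hence $\mu$ jumps either all along such a component or nowhere along it. Let $\Delta$ be the union of the finitely many arcs and circles along which it jumps.

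Cut $S$ open along $\Theta$, so that $F$ becomes the interior of a surface with boundary. Both $\mu$ and the labels define functions on this boundary, and they agree outside a compact set. The first jumps exactly at the ends of the arcs of $\Delta$, and the second exactly at $p$ and $q$. So they differ along finitely many disjoint circles and compact arcs, whose endpoints are precisely these jump points.

Change $\mu$ on a thin strip along each of these circles and arcs. We let a strip end on $\Delta$ at an endpoint of the first kind and taper to $p$ or $q$ at one of the second kind. In $\Delta$, this replaces short end segments by the inner edges of the strips. Now $\Delta$ consists of one tame arc from $p$ to $q$ and finitely many tame circles. These are pairwise disjoint and meet $\Theta$ only in $p$ and $q$. Moreover, $\mu$ jumps exactly along $\Delta$ and agrees with the labels on all sides.

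If $\Delta$ is not connected, then, since $F$ is connected, some arc in $F$ joins two different components of $\Delta$ and meets $\Delta$ only in its endpoints. Changing $\mu$ on a thin band along this arc replaces the two components by their band sum. This takes place in a compact subset of $F$, so it preserves the properties above. After finitely many steps $\Delta$ is a single arc. Every component of $F\sm\Delta$ contains one of its two sides, and $\mu$ distinguishes them. So the components are $\mu^{-1}(0)$ and $\mu^{-1}(1)$.
\end{proof}

\section{Limits of pinches}

\begin{definition}
A continuous surjection $p\colon X'\to X$ of compactified surfaces is a \emph{pinch} at $t\in S$ if
\begin{enumerate}
\item over $X\sm\{t\}$ it is a homeomorphism which identifies the surface parts and their orientations, and
\item $p^{-1}(U)\cap S'$ is connected for every connected open $U\subseteq S$ containing $t$.
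\end{enumerate}
A sequence $X_0\leftarrow X_1\leftarrow\cdots$ of pinches is \emph{dense} if every non-empty open subset of every $S_k$ has non-planar preimage in $S_l$ for some $l\geq k$.
\end{definition}

Given such a sequence, we write $t_k\in S_k$ for the point at which $X_{k+1}\to X_k$ is a pinch. We write $E_k\subset S_k$ for the countable set of the images of all $t_l$ with $l\geq k$.

\begin{example}\label{ex:standard}
Let $X_0$ be a torus and let $X_{k+1}=X_k\# T^2\to X_k$ collapse a one-holed torus to a point $t_k$. Choose these points so that every $E_k$ is dense. Choose inductively discs $D_k$ about $t_k$ whose boundaries miss $E_k$. We take $D_k$ so small that its images in $X_0,\dots,X_k$ have diameter less than $2^{-k}$ and miss the boundaries of the earlier discs. This exhibits a weak Jakobsche sequence for the torus in the sense of \cite[Definition 1.1]{Swi20}. Its limit is $\Pi$ by definition.
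\end{example}

\begin{theorem}\label{thm:recognition}
The inverse limit of a dense sequence of pinches between compactified surfaces is homeomorphic to $\Pi$.
\end{theorem}
\begin{proof}
By Example~\ref{ex:standard}, it suffices to show that the limits $X$ and $X'$ of any two such sequences are homeomorphic. We will give them combinatorially isomorphic sequences of tilings.

\smallskip\noindent\underline{Tilings.} By a \emph{pattern} in $X$ we mean a tame graph $\Theta\subset X_k\sm E_k$ for some $k$. Its \emph{type} consists of the abstract graph, the cyclic orders at the vertices, and the partition of the sides into faces. Its \emph{tiles} are the preimages in $X$ of the closures of its faces. By Lemma~\ref{lem:faces}, the tiles cover $X$, and two of them meet exactly when the two faces have corners at a common vertex. This depends only on the type. By the definition of a pinch, a pattern in $X_k$ lifts to a pattern in $X_{k+1}$ with the same type and the same tiles. We identify the two.

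Let $\Theta\subset X_k$ be a pattern, and let $\Theta^+\supset\Theta$ be any tame graph. The homeomorphisms of $X_k$ which fix $\Theta$ and $X_k\sm S_k$ pointwise form a completely metrisable group. For each $e\in E_k$, those $h$ with $e\notin h(\Theta^+)$ form a dense open subset. By Baire's theorem, an arbitrarily small $h$ moves $\Theta^+$ to a pattern of the same type. We may therefore disregard the sets $E_k$ when enlarging a pattern.

In particular, every pattern is contained in one with arbitrarily small tiles. Indeed, for large $k$ the fibres of $X\to X_k$ are uniformly small, hence so are the preimages of sufficiently small sets, and Lemma~\ref{lem:fine} applies.

\smallskip\noindent\underline{Moves.} Every enlargement of a pattern is a finite sequence of the following moves:
\begin{enumerate}
\item subdividing an edge at a point of the surface part;
\item adding an edge from a corner to a new leaf;
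\item adding an edge between two distinct leaves.
\end{enumerate}
Suppose that patterns $\Theta$ in $X$ and $\Theta'$ in $X'$ have been given an isomorphism of types. We claim that any move on $\Theta$ can be copied on $\Theta'$ so that the isomorphism extends.

This is clear for (1). In (2) and (3), the new edge $\gamma$ runs through a single face $F$, and every component of $F\sm\gamma$ contains a side of $\gamma$. In (2) the two sides are connected around the new leaf, so $F\sm\gamma$ is connected. Any short arc at the corresponding corner of $\Theta'$ is then a copy.

In (3), suppose first that $F\sm\gamma$ is connected. By density, we may lift $\Theta'$ until the corresponding face $F'$ is non-planar. Join the corresponding leaves by an arc in $F'$ which crosses some circle in $F'$ exactly once. That circle connects the two sides of the arc, so the arc is a copy of $\gamma$.

Otherwise $F\sm\gamma$ has two components. Label each side in $F$ by the component that contains it. The labels change at the two leaves and at no other corner. Transfer them to $\Theta'$, and let Lemma~\ref{lem:divide} provide the copy. This proves the claim.

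\smallskip\noindent\underline{The homeomorphism.} Begin with a single small arc on either side. Enlarge the patterns in $X$ and in $X'$ alternately, copying each enlargement to the other side. We obtain sequences of finite closed covers of $X$ and $X'$, both with mesh tending to $0$, in which each tile is the union of its subtiles at the next stage. At each stage there is a bijection $T\mapsto T'$ of tiles which preserves the subtile relation and under which two tiles meet if and only if their images do.

For $x\in X$, choose a sequence of successive subtiles $T_n\ni x$ and let $\phi(x)$ be the unique point of $\bigcap T_n'$. Two such sequences meet at every stage, so $\phi(x)$ is well-defined. It follows that $\phi(T)\subseteq T'$ for every tile. The tiles of a given stage which contain $x$ cover a neighbourhood of $x$, so $\phi$ is continuous. The symmetric construction gives its inverse.
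\end{proof}

\section{Compactified links}

Let $H$ be a hyperbolic group with $\dim\partial H\leq1$. We now construct the surfaces that will serve as links.

\begin{construction}\label{con:link}
Let $\Sigma$ be a closed oriented Riemannian surface whose genus exceeds the minimal number of generators of $H$. Identify $\Sigma$ with the boundary of a regular neighbourhood of a finite simplicial graph $\Gamma_0\subset\R^3$. Choose a surjection $\pi_1\Gamma_0\to H$ with non-trivial kernel, and let $\Gamma\to\Gamma_0$ and $S\to\Sigma$ be the associated $H$-covers.

Then $S$ is a union of holed spheres $S_u$, one for each vertex $u$ of $\Gamma$, glued along circles $m_e$, one for each edge $e$. It is non-planar, since $\Gamma$ contains a cycle. As $H$ acts freely and geometrically on $S$, we have the Gromov compactification
\[
\ol S=S\cup Z,\qquad Z=\partial H.
\]
\end{construction}

Fix a metric on $\ol S$, and regard each vertex $u$ as a point in the interior of $S_u$. If vertices $u_n$ and $u_n'$ converge to $z\in Z$, then by hyperbolicity the pieces $S_u$ along a geodesic of $\Gamma$ from $u_n$ to $u'_n$ converge uniformly to $z$. By compactness, the vertex set of a geodesic of $\Gamma$ is small in $\ol S$ whenever its endpoints are close.

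\begin{lemma}\label{lem:forest}
Let $D$ be a set of vertices such that $\ol D\cap Z$ is totally disconnected, and let $\eta>0$. There is a forest $T\subseteq\Gamma$ with finitely many components which contains $D$ and whose vertices lie within $\eta$ of $D$, with the following property. The vertices in the neighbourhoods of each end of $T$ converge to a single point of $\ol D\cap Z$, and distinct ends give distinct points.
\end{lemma}
\begin{proof}
The compact set $\ol D$ is totally disconnected, and $D$ is a dense set of isolated points in it. Choose successively finer partitions of $\ol D$ into finitely many clopen sets, with mesh tending to $0$. Choose a vertex of $D$ in each member, and join it by geodesics of $\Gamma$ to the vertices chosen in its children. Let $T_0$ be the union of these vertices and geodesics. It has finitely many components, it contains $D$, and it accumulates only at $\ol D\cap Z$. If the first partition is fine enough, it lies within $\eta$ of $D$.

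The neighbourhoods of an end of a subgraph of $T_0$ accumulate at a connected subset of $\ol D\cap Z$, hence at a single point. Let $z\in\ol D\cap Z$, and let $A$ be the member of the $n$th partition containing $z$. Any vertex of $T_0$ sufficiently close to $z$ lies on a geodesic belonging to a descendant of $A$. It is thus joined to the vertex chosen in $A$ through geodesics with endpoints in $A$. For large $n$ these stay close to $z$. So rays of $T_0$ converging to $z$ define the same end.

Finally, every connected locally finite graph has a spanning tree whose inclusion is bijective on ends \cite[\S8.2]{Die17}. Replace each component of $T_0$ by such a tree.
\end{proof}

\begin{proposition}\label{prop:link}
The space $\ol S$ is a compactified surface.
\end{proposition}
\begin{proof}
Condition (C1) follows from the remark on geodesics above. Let $K$, $C$ and $U$ be as in (C2).

Since $\dim Z\leq1$, there is an $F_\sigma$-set $Z'\subseteq Z$ such that $Z'$ and $Z\sm Z'$ both have dimension at most $0$. By the countable sum theorem, $\dim(Z'\cup C)\leq0$. Disjoint closed sets in a compact metric space can be separated by a closed set missing any given $0$-dimensional subset \cite[\S\S1.2--1.5]{Eng78}. Hence there are arbitrarily small open neighbourhoods $O$ of $K$ in $\ol S$ whose frontier meets $Z$ in a totally disconnected set $C'$ disjoint from $K\cup C$.

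Colour a vertex $1$ if it lies in $O$, and $0$ otherwise. Let $D$ consist of the endpoints of the edges which join different colours. Then $\ol D\cap Z\subseteq C'$, so Lemma~\ref{lem:forest} gives a forest $T$. Taking $O$ and $\eta$ small, we may assume that all $S_u$ with $u\in O\cup T$ lie in a compact subset of $U$.

Colour the edges outside $T$ as follows. If an edge has an endpoint outside $T$, give it the colour of that endpoint. This is unambiguous because $D\subseteq T$. If both endpoints lie in $T$, give it colour $0$.

For each edge $e$ of $T$, choose an arc $I_e\subset m_e$. For each vertex $u$ of $T$, choose a holed disc $N_u\subset S_u$ such that
\begin{itemize}
\item its outer boundary meets $\partial S_u$ exactly in the arcs $I_e$ of the edges of $T$ at $u$;
\item its holes are exactly the circles $m_e\subset\partial S_u$ of colour $1$.
\end{itemize}
The set $S_u\sm N_u$ is connected. Indeed, after all holes of $S_u$ are filled in, the filled $N_u$ and the discs attached to it along the $I_e$ form a single disc in a sphere.

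Let $N$ be the union of the $N_u$ for $u\in T$ and the $S_u$ for $u\notin T$ of colour $1$. Let $J$ be the closure in $\ol S$ of the frontier of $N$ in $S$, and let $\lambda$ be the indicator function of $N$ on $S\sm J$. We claim that $(J,\lambda)$ is a cut.

For a component $T'$ of $T$, glue the filled discs $N_u$ along the arcs $I_e$. The result is a planar thickening of the tree $T'$, and adding its ends makes it a closed disc. By Lemma~\ref{lem:forest}, the boundaries of these finitely many discs map continuously and injectively to $\ol S$. Their image is $J$, and $J\cap Z\subseteq C'$. When they are oriented as boundaries, $\lambda$ witnesses (T1).

For (T2), let $z\in J\cap Z$. Take a branch $T''$ of $T$ containing the end $z$, with all its pieces in a given neighbourhood of $z$. The left germs near $z$ lie in the interior of $\bigcup_{u\in T''}N_u$. The right germs near $z$ lie in $\bigcup_{u\in T''}(S_u\sm N_u)$. Both sets miss $J$ and are connected, as adjacent terms meet along $I_e$ and $m_e\sm I_e$, respectively. This proves the claim.

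Vertices near $K$ lie in $O$ and not in $T$, so $\lambda=1$ near $K$. The closure of $N$ lies in $U$ by construction.
\end{proof}

\section{Groups with Pontryagin sphere boundary}

\begin{theorem}\label{thm:main}
A hyperbolic group $H$ is a quasiconvex subgroup of infinite index in a hyperbolic group $G$ with $\partial G\cong\Pi$ if and only if $\dim\partial H\leq1$. In that case $G$ can be chosen so that it retracts onto $H$, so that $H$ acts faithfully on $\partial G$, and so that $G$ is torsion-free if $H$ is.
\end{theorem}

Fix $H$ with $\dim\partial H\leq1$. We will construct $G$ together with a negatively curved $G$-space $Y$. When $H$ is infinite, $Y$ is not locally compact and the action is not proper, so the hyperbolicity of $G$ and the description of its boundary need separate arguments. The proof of Theorem~\ref{thm:main} is assembled at the end of the section.

\subsection{The reflection group}

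\begin{construction}
Tile $\Hy^2$ by regular heptagons with angles $2\pi/3$. Let $R$ be their circumradius and $\ell$ the distance between adjacent centres, so that $\cosh\ell=\cosh^2R+\frac12\sinh^2R$. Define $b>0$ by $\coth^2b=\cosh\ell$. Then $\tanh b\cosh R<1$. We may therefore define a bounded function $h\colon\Hy^2\to[b,\infty)$ by
\[
\tanh h(x)=\tanh b\cdot\cosh d(x,s),
\]
where $s$ is the centre of a heptagon containing $x$.

Write $\Hy^3$ as $\R\times\Hy^2$ with the metric $dt^2+\cosh^2t\,g_{\Hy^2}$. The graph of $h$ consists of totally geodesic heptagons meeting at right angles. Indeed, in the hyperboloid model the point $(t,x)$ is $x\cosh t+e\sinh t$, where $e$ is a unit normal to $\Hy^2$. The graph over the heptagon at $s$ is then orthogonal to $s\sinh b+e\cosh b$. For adjacent centres these vectors are orthogonal to each other, by the choice of $b$.

Choose $t_0$ at which the tangent line to $\cosh$ at $b/2$ is negative, and $\alpha>0$ with $\alpha(b/2-t_0)<\cosh(b/2)$. Convex interpolation gives a smooth function $f$ on $[t_0,\infty)$, with $f''>0$ on $(t_0,\infty)$, such that
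\[
f(t)=\alpha\sinh(t-t_0)\ \text{ near }t_0,\qquad f(t)=\cosh t\ \text{ for }t\geq b/2.
\]
\end{construction}

\begin{construction}
The symmetry group of the tiling is residually finite. So there is a closed oriented hyperbolic surface $\Sigma$, tiled by these heptagons, with injectivity radius greater than $\max(\pi/\alpha,10R)$ and with genus large enough for Construction~\ref{con:link}. Let $S$ be the cover given there. Define
\[
Q=\{(t,x): x\in S,\ t_0\leq t\leq h(x)\}/(\{t_0\}\times S),
\]
with the metric $dt^2+f(t)^2g_S$. It is a cone whose base is tiled by right-angled heptagons.

Let $W$ be the right-angled Coxeter group with one generator for each heptagon of $S$, where two generators commute when the heptagons are adjacent. Let $Y=(W\times Q)/{\sim}$ with its path metric. Here $(w,y)\sim(w',y)$ if $w^{-1}w'$ lies in the subgroup generated by the heptagons containing $y$. The group
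\[
G=W\rtimes H
\]
acts cocompactly on $Y$ by isometries. It is transitive on the set $V$ of cone points, and $H$ is the stabiliser of the cone point $o$ of $\{1\}\times Q$.
\end{construction}

\begin{lemma}
The space $Y$ is complete and \textup{CAT}$(\kappa)$ for some $\kappa<0$, and $Y\sm V$ is a Riemannian $3$-manifold.
\end{lemma}
\begin{proof}
Along the heptagons, $Y$ is locally isometric to $\Hy^3$. Elsewhere in $Y\sm V$, the sectional curvatures lie between $-f''/f$ and $-(1+f'^2)/f^2$. These functions are negative, and they are at most $-1$ near $t_0$ and for $t\geq b/2$.

Near a cone point, $Y$ is the hyperbolic cone on $(S,\alpha^2g_S)$. This surface is complete, negatively curved and has injectivity radius greater than $\pi$, so it is CAT$(1)$. The cone is therefore CAT$(-1)$ \cite[II.3.14]{BH99}. Completeness of $Y$ follows from that of the cone and from cocompactness.

Each chamber $wQ$ with $w\neq1$ meets the union of the chambers of smaller word length in one, two or three pairwise adjacent heptagons, and these form a disc. Since $Q$ is contractible, $Y$ is simply connected (see \cite[Chapters 8, 9 and 11]{Dav08}). The Cartan--Hadamard theorem \cite[II.4.1]{BH99} concludes the proof.
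\end{proof}

For $v\in V$, let $L_v\cong(S,\alpha^2g_S)$ be its link, with path metric $d_v$ and compactification $\ol L_v=L_v\cup Z_v\cong\ol S$. For $y\in Y\cup\partial_\infty Y$ other than $v$, let $\log_vy\in L_v$ be the initial direction of $[v,y]$. We abbreviate $d_v(\log_vy,\log_vy')$ to $d_v(y,y')$. The Alexandrov angle at $v$ is $\min(d_v,\pi)$, so
\begin{equation}\label{eq:angle}
v\in[y,y']\iff d_v(y,y')\geq\pi.
\end{equation}
Every geodesic extends to a ray, and geodesics branch only at points of $V$.

Fix $\varepsilon>0$ such that the balls $B(v,2\varepsilon)$ are disjoint hyperbolic cones. Let $Y_0$ be the complement of the open balls $B(v,\varepsilon)$, with its own path metric $d_0$. Then $G$ acts geometrically on $Y_0$. We identify $\partial B(v,\varepsilon)$ with $L_v$, whose metric is proportional.

For $x,y\in Y_0$, let $I(x,y)$ be a path obtained from $[x,y]$ by replacing each passage through a ball $B(v,\varepsilon)$ with a shortest path in $L_v$. By \eqref{eq:angle}, the endpoints of this \emph{detour} lie within $\pi$ of $\log_vx$ and $\log_vy$. They equal these points if $d_v(x,y)\geq\pi$.

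\begin{proposition}\label{prop:hyperbolic}
The space $Y_0$ is Gromov hyperbolic, and the paths $I(x,y)$ are at uniformly bounded Hausdorff distance from geodesics of $Y_0$. In particular, $G$ is hyperbolic.
\end{proposition}
\begin{proof}
Apply the criterion of Masur--Schleimer and Bowditch \cite[Proposition 3.1]{Bow14} to the graph on $Y_0$ which joins points at distance at most $1$. It gives both statements once we know that
\begin{enumerate}
\item $I(x,y)$ has uniformly bounded diameter when $d_0(x,y)\leq1$;
\item $I(x,y)$ lies in a uniform $d_0$-neighbourhood of $I'=I(x,z)\cup I(z,y)$ for all $x,y,z$.
\end{enumerate}
The geodesic $[x,y]$ meets at most $1+d(x,y)/2\varepsilon$ of the balls. So the length of $I(x,y)$ is bounded in terms of $d(x,y)$ and $\sup_vd_v(x,y)$. Angle comparison gives $d_v\leq d_0/\varepsilon$, and (1) follows.

For (2), we first make an observation:
\begin{itemize}
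\item[$(*)$] If $\{\log_vx,\log_vy,\log_vz\}$ has diameter at least $2\pi$, then each of these three points is within $\pi$ of $I'\cap L_v$.
\end{itemize}
Indeed, we may assume by symmetry that $d_v(x,z)\geq\pi$. Then $\log_vx$ and $\log_vz$ lie on $I(x,z)$. The point $\log_vy$ either lies on $I(z,y)$ or is within $\pi$ of $\log_vz$.

Let $p\in[x,y]\cap Y_0$. As $Y$ is hyperbolic, there is a point $q\in([x,z]\cup[z,y])\cap Y_0$ with $d(p,q)$ uniformly bounded. If $d_v(p,q)\leq4\pi$ for all $v$, then $d_0(p,q)$ is bounded too. Otherwise let $v$ be the first cone point on $[p,q]$ with $d_v(p,q)>4\pi$. The point $\log_vp\in L_v$ lies on $[p,q]$ before $v$, so it is at bounded $d_0$-distance from $p$. One of $[x,p]$ and $[p,y]$ misses $v$, and similarly for $q$. So each of $\log_vp$ and $\log_vq$ is within $\pi$ of one of the three points in $(*)$. Thus $(*)$ applies, and $\log_vp$ is within $2\pi$ of $I'$.

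Now let $p$ lie on the detour of $I(x,y)$ at $v$. If $d_v(x,y)<2\pi$, the detour has length less than $4\pi$, and we use the previous case. Otherwise it is a geodesic of $L_v$ from $\log_vx$ to $\log_vy$. Complete it to a geodesic triangle in $L_v$ with third vertex $\log_vz$, using the detours of $I'$ for the sides of length at least $\pi$. By $(*)$, the two new sides lie within $2\pi$ of $I'$. Since $L_v$ is Gromov hyperbolic, $p$ is uniformly close to one of them.
\end{proof}

\subsection{The boundary}

\begin{definition}
Let
\[
X=\partial_\infty Y\amalg\coprod_{v\in V}Z_v.
\]
Define $\beta\colon Y_0\cup X\to Y\cup\partial_\infty Y$ by sending $Z_v$ to $v$ and every other point to itself. For $\xi\in X$, set $\log_v\xi=\xi$ if $\xi\in Z_v$, and $\log_v\xi=\log_v\beta(\xi)$ otherwise. Give $X$ the coarsest topology for which all the maps $\log_v\colon X\to\ol L_v$ are continuous.
\end{definition}

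These countably many maps separate points, since two distinct rays from $o$ part at a cone point. So $X$ is metrisable.

We say that a sequence $y_n$ in $Y_0\cup X$ \emph{tends to} $\xi\in X$ if either
\begin{itemize}
\item $\xi\in\partial_\infty Y$ and $\beta(y_n)\to\xi$ in the cone topology, or
\item $\xi\in Z_v$ and $\log_vy_n\to\xi$.
\end{itemize}
In both cases $\log_wy_n\to\log_w\xi$ for every $w\in V$. In the second case this is because, for $w\neq v$, the geodesic $[w,\beta(y_n)]$ eventually contains $v$ by \eqref{eq:angle}.

\begin{lemma}\label{lem:tends}
A sequence in $Y_0\cup X$ with no accumulation point in $Y_0$ has a subsequence which tends to a point of $X$. In particular, $X$ is compact, and a sequence in $X$ converges to $\xi$ if and only if it tends to $\xi$.
\end{lemma}
\begin{proof}
Pass to a subsequence for which $\log_vy_n$ converges in $\ol L_v$ for every $v$. If some limit lies in $Z_v$, we are done. Otherwise each $v$ occurs only finitely often among the $\beta(y_n)$. Hence these points have no accumulation point in $Y$.

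Let $c_n$ be the unit-speed geodesic from $o$ to $\beta(y_n)$, continued as a constant path if it ends. Let $r$ be the supremum of the times up to which the $c_n$ converge, and suppose that $r<\infty$. By completeness, $c_n(r)$ converges to a point $y$. Since the endpoints do not accumulate, the lengths of the $c_n$ eventually exceed $r$ by a definite amount.

If $y\notin V$, then the geodesic equation near $y$ extends the convergence beyond $r$. If $y\in V$, then the geodesics $[y,\beta(y_n)]$ converge on $[0,\varepsilon]$, because their initial directions converge in $L_y$. By convexity of the metric, the $c_n$ then converge on $[0,r+\varepsilon]$. Both cases contradict the choice of $r$. So the $c_n$ converge to a ray.
\end{proof}

\begin{proposition}\label{prop:boundary}
There is a $G$-equivariant homeomorphism $\partial G\cong X$.
\end{proposition}
\begin{proof}
Let sequences $x_n$ and $y_n$ in $Y_0$ tend to $\xi$ and $\eta$. We claim that the paths $I(x_n,y_n)$ leave every compact set if $\xi=\eta$, and that they eventually meet a fixed compact set if $\xi\neq\eta$.

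If $\xi=\eta\in\partial_\infty Y$, then $[x_n,y_n]$ leaves every bounded subset of $Y$, which suffices.

Suppose that $\xi=\eta\in Z_v$. By \eqref{eq:angle}, every point of $[x_n,y_n]\cap Y_0$ has its direction at $v$ within $\pi$ of $\log_vx_n$ or $\log_vy_n$. For points on the detours at other cone points, the same holds with $2\pi$, since the balls are convex. The detour at $v$, if there is one, is a geodesic of $L_v$ with both endpoints converging to $\xi$. So $\log_vI(x_n,y_n)$ leaves every compact subset of $L_v$, which suffices.

If $\xi\neq\eta$ lie in the same $Z_v$, then the detour at $v$ is a geodesic of $L_v$ whose endpoints converge to distinct points of $Z_v$. It meets a fixed compact set.

Finally, suppose that $\beta(\xi)\neq\beta(\eta)$. If either of these is a cone point, then it eventually lies on $[x_n,y_n]$, by \eqref{eq:angle}. So $[x_n,y_n]$ contains a segment whose endpoints converge to $\beta(\xi)$ and $\beta(\eta)$. As $\kappa<0$, these segments come arbitrarily close to any given point of $[\beta(\xi),\beta(\eta)]$. Choosing that point in the interior of $Y_0$ proves the claim.

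By Proposition~\ref{prop:hyperbolic}, two sequences in $Y_0$ which converge in $\partial G$ and tend to points of $X$ therefore have the same limit in $\partial G$ if and only if they have the same limit in $X$. Every point of $X$ is approached by a sequence in $Y_0$. Together with Lemma~\ref{lem:tends}, this gives an equivariant bijection $\psi\colon\partial G\to X$ such that every sequence in $Y_0$ converging to $a$ tends to $\psi(a)$. A diagonal argument shows that each $\log_v\circ\psi$ is continuous. So $\psi$ is continuous, and hence a homeomorphism.
\end{proof}

\subsection{The boundary as a limit of pinches}

For a locally compact pseudomanifold one would now use concentric spheres, as in \cite{Swi20}. In $Y$ a ball can contain infinitely many cone points, so we use thin neighbourhoods of finite trees instead.

\begin{construction}
Enumerate $V$ as $v_0=o,v_1,v_2,\dots$ in such a way that
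\[
T_k=[o,v_0]\cup\dots\cup[o,v_k]
\]
contains no cone points besides $v_0,\dots,v_k$. Choose $0<\varepsilon_k<\varepsilon/4$ so small that all other cone points are at distance greater than $\varepsilon_k$ from $T_k$, and that $T_k$ meets each $B(v_i,4\varepsilon_k)$, $i\leq k$, only in radii. Set
\[
S_k=\{y\in Y:d(y,T_k)=\varepsilon_k\}.
\]
Along a geodesic from $o$, the distance to $T_k$ is the minimum of finitely many non-negative convex functions vanishing at $o$. So it is strictly increasing once it is positive. Every ray from $o$ thus crosses $S_k$ exactly once, and so does $[o,v_l]$ for $l>k$.

Consider the directions at $v_i$ which are at distance greater than $\pi$ from all the radii in $T_k$. In these directions, $S_k\cap B(v_i,2\varepsilon_k)$ coincides with the sphere of radius $\varepsilon_k$. It is thereby identified with the complement of a compact subset of $L_{v_i}$. The rest of $S_k$ is compact. Indeed, it is closed, and it lies in the union of finitely many cones on compact sets and the exponential image of a compact set of tangent vectors along $T_k$. We obtain a compactification
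\[
X_k=S_k\cup Z_{v_0}\cup\dots\cup Z_{v_k}
\]
which agrees with $\ol L_{v_i}$ near $Z_{v_i}$.

Define $q_k\colon X\to X_k$ to be the identity on $Z_{v_0},\dots,Z_{v_k}$, and to send any other $\xi$ to the point where $[o,\beta(\xi)]$ crosses $S_k$.
\end{construction}

\begin{proposition}\label{prop:pinches}
The spaces $X_k$ are compactified surfaces and form a dense sequence of pinches with inverse limit $X$.
\end{proposition}
\begin{proof}
We first check that $S_k$ is a surface. Let $y\in S_k$. Near $y$, the space $Y$ is a Riemannian manifold, in which the sphere about $o$ through $y$ bounds a convex set with non-empty interior. So this sphere is a surface near $y$. Geodesics from $o$ depend continuously on their endpoints and extend uniquely near $y$, and each crosses the sphere and $S_k$ once. Sliding along them gives a homeomorphism between neighbourhoods of $y$ in the two sets.

Conditions (C1) and (C2) concern arbitrarily small neighbourhoods of the $Z_{v_i}$, so they follow from Proposition~\ref{prop:link}. Connectedness and orientability will follow by induction below, starting from $X_0\cong\ol S$.

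The map $q_k$ is surjective because geodesics extend. To see that it is continuous, let $\xi_n$ tend to $\xi$.
\begin{itemize}
\item If $\xi\in\partial_\infty Y$, then the geodesics from $o$ converge, hence so do their crossing points.
\item If $\xi\in Z_{v_l}$ with $l>k$, then the geodesics eventually contain $v_l$, so $q_k(\xi_n)=q_k(\xi)$.
\item If $\xi\in Z_{v_i}$ with $i\leq k$, then eventually $q_k(\xi_n)$ is identified with $\log_{v_i}\xi_n$.
\end{itemize}
So $q_k$ is a quotient map of compact spaces.

Geodesics branch only at cone points. Hence distinct points $\xi$ and $\eta$ have the same image under $q_k$ exactly when $[o,\beta(\xi)]$ and $[o,\beta(\eta)]$ share some $v_l$ with $l>k$. It follows that $q_k=p_kq_{k+1}$ for a continuous surjection $p_k\colon X_{k+1}\to X_k$. It also follows that the $q_k$ together separate points, so that $X=\varprojlim X_k$.

Let $w=v_{k+1}$, and let $t_k$ be the point where $[o,w]$ crosses $S_k$. By the description of the fibres, $p_k$ is bijective over $X_k\sm\{t_k\}$. Being closed, it is a homeomorphism there. By \eqref{eq:angle}, the set $M=p_k^{-1}(t_k)\cap S_{k+1}$ is identified with the complement in $L_w$ of the open ball of radius $\pi$ about $\log_wo$. The injectivity radius of $L_w$ exceeds $\pi$, so $M$ is a connected, orientable, non-planar surface with one boundary circle.

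If $U\ni t_k$ is open and connected in $S_k$, then $p_k^{-1}(U)\cap S_{k+1}$ is the union of the connected sets $U\sm\{t_k\}$ and $M$. The closure of the first contains $\partial M$, so the union is connected. In particular, $S_{k+1}$ is connected. The circle $\partial M$ separates it into two orientable pieces, so it has an orientation extending that of $S_k\sm\{t_k\}$. Thus $X_{k+1}$ is a compactified surface and $p_k$ is a pinch.

For density, let $U\subseteq S_k$ be open and non-empty, and choose a ray from $o$ through $U$. By cocompactness, some sequence of cone points converges to its endpoint. So $[o,v_l]$ crosses $U$ for some $l>k$. The preimage of $U$ in $S_l$ then contains the non-planar surface $M$ belonging to $v_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\dim\partial H\leq1$. The group $G=W\rtimes H$ is hyperbolic by Proposition~\ref{prop:hyperbolic}. Its boundary is $\Pi$ by Propositions~\ref{prop:boundary} and~\ref{prop:pinches} and Theorem~\ref{thm:recognition}. The subgroup $H$ has infinite index. It is a retract, so it is undistorted and hence quasiconvex. It acts faithfully on $X$, because it acts freely on $L_o$ and $\log_o\colon X\to\ol L_o$ is an equivariant surjection.

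Let $n$ be the number of heptagons of $\Sigma$. Let $W_0$ be the kernel of the $H$-invariant homomorphism $W\to(\Z/2)^n$ which sends each heptagon of $S$ to its image in $\Sigma$. A finite subgroup of $W$ is conjugate into one generated by pairwise adjacent heptagons, and these have distinct images in $\Sigma$. So $W_0$ is torsion-free. If $H$ is torsion-free, we replace $G$ by its finite-index subgroup $W_0\rtimes H$.

Conversely, suppose that $H$ is quasiconvex of infinite index in a hyperbolic group with boundary $\Pi$. Then $\partial H$ is a proper closed subset of $\Pi$. In the sequence of Example~\ref{ex:standard}, its projections are eventually proper closed subsets of connected surfaces, so they have no \v{C}ech cohomology above degree $1$. The same holds for their inverse limit $\partial H$. By Bestvina--Mess, $\dim\partial H\leq1$.
\end{proof}

\section{Actions on pseudomanifolds}

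Throughout this section, $\Lambda$ denotes the fundamental group of a closed oriented surface of genus at least $2$, and $g$ denotes a generator of $\Z/3$.

\begin{lemma}\label{lem:smith}
If $\Z/3\times\Lambda$ acts properly by homeomorphisms on a contractible $3$-pseudomanifold $P$, then $g$ acts trivially.
\end{lemma}
\begin{proof}
Let $M\subseteq P$ be the set of points near which $P$ is a $3$-manifold, possibly with boundary. It is open and invariant. It contains the complement of the $1$-skeleton, which is connected and dense, so it is itself connected and dense.

Suppose that $g$ acts non-trivially. Then it acts non-trivially on $M$, which we double if it has boundary. By local Smith theory \cite[V.20]{Bre97}, each component of the fixed set there is an $\F_3$-cohomology manifold of even codimension. A component of codimension $0$ would be open and closed, so each has dimension $1$ and is a $1$-manifold \cite[V.16]{Bre97}. The remaining fixed points of $P$ lie in the $1$-skeleton. By the countable sum theorem, $\dim P^g\leq1$.

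By global Smith theory \cite[II.19]{Bre97}, $P^g$ is $\F_3$-acyclic. The torsion-free group $\Lambda$ acts on it freely and properly. The Cartan--Leray spectral sequence therefore gives
\[
\check H^2(P^g/\Lambda;\F_3)\cong H^2(\Lambda;\F_3)\neq0.
\]
This contradicts $\dim P^g/\Lambda\leq1$.
\end{proof}

\begin{corollary}\label{cor:first}
There is a hyperbolic group with boundary $\Pi$ which admits no proper action by homeomorphisms on a contractible $3$-pseudomanifold.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to $H=\Z/3\times\Lambda$, whose boundary is a circle. The kernel of a proper action of $G$ is a finite normal subgroup, so it acts trivially on $\partial G$. By Lemma~\ref{lem:smith} it would contain $g$. But $H$ acts faithfully on $\partial G$.
\end{proof}

Sandhu and Thom \cite{ST26} construct a finite, locally CAT$(-1)$ triangle complex whose fundamental group $A_0$ is not sofic. Thus $A_0$ is torsion-free and hyperbolic, has a finite $2$-dimensional classifying space, and is not residually finite. We use it to force $g$ into every subgroup of finite index.

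\begin{corollary}\label{cor:virtual}
There is a hyperbolic group with boundary $\Pi$ no finite-index subgroup of which admits a proper action by homeomorphisms on a contractible $3$-pseudomanifold. It is not virtually the fundamental group of any aspherical $3$-pseudomanifold.
\end{corollary}
\begin{proof}
Let $a_0\neq1$ lie in every finite-index subgroup of $A_0$. Let $A=A_0*A_0$, and let $a\in A$ be the product of the two copies of $a_0$. Then $a$ lies in every finite-index subgroup of $A$. It is not a proper power, so $\langle a\rangle$ is malnormal in $A$. Choose $1\neq\gamma\in\Lambda$, and set
\[
H=A*_{a=\gamma}(\Z/3\times\Lambda)*_{g\gamma=a}A.
\]
An amalgam of hyperbolic groups over a cyclic subgroup which is malnormal in one factor is hyperbolic \cite{BF92,KhM98}. Applying this twice shows that $H$ is hyperbolic.

The vertex groups act geometrically on contractible $2$-complexes, and the edge groups act geometrically on lines. So $H$ acts geometrically on the associated tree of spaces, which is a contractible $2$-complex. Hence $H^n(H;\Z H)=0$ for $n\geq3$, and $\dim\partial H\leq1$. Let $G$ be given by Theorem~\ref{thm:main}.

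A finite-index subgroup $G'\leq G$ contains both copies of $a$, that is, $\gamma$ and $g\gamma$. So it contains $\Z/3\times(\Lambda\cap G')$, and $\Lambda\cap G'$ is again a closed surface group. Since $\partial G'=\partial G$, the proof of Corollary~\ref{cor:first} applies to $G'$. Finally, $G'$ has torsion, so it is not the fundamental group of any finite-dimensional aspherical complex.
\end{proof}

We close with two consequences for torsion-free groups.

\begin{corollary}\label{cor:sofic}
There is a torsion-free hyperbolic group with boundary $\Pi$ which is not sofic.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to $A_0$.
\end{proof}

\begin{corollary}\label{cor:EG}
Suppose that every torsion-free hyperbolic group with boundary $\Pi$ is the fundamental group of a closed aspherical $3$-pseudomanifold whose vertex links are closed connected surfaces. Then every hyperbolic group of cohomological dimension $2$ has a $2$-dimensional classifying space.
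\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, such a group is the fundamental group of an infinite-sheeted cover $P$ of an aspherical pseudomanifold as in the statement. The dual graph of $P$ is infinite, connected and locally finite, so it has a spanning forest with one-ended components. Match each $3$-simplex with the $2$-face leading towards its end. Each $3$-simplex has finitely many predecessors in the forest. So $P$ is obtained by a sequence of elementary expansions from the $2$-complex of unmatched simplices.
\end{proof}

\begin{thebibliography}{DLMR25}

\bibitem[BF92]{BF92} M. Bestvina and M. Feighn. A combination theorem for negatively curved groups. \emph{J. Differential Geom.} 35 (1992).

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BLW10]{BLW10} A. Bartels, W. L\"uck and S. Weinberger. On hyperbolic groups with spheres as boundary. \emph{J. Differential Geom.} 86 (2010).

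\bibitem[BM91]{BM91} M. Bestvina and G. Mess. The boundary of negatively curved groups. \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem[Bow14]{Bow14} B. H. Bowditch. Uniform hyperbolicity of the curve graphs. \emph{Pacific J. Math.} 269 (2014).

\bibitem[Bre97]{Bre97} G. E. Bredon. \emph{Sheaf theory}. 2nd ed. Springer, 1997.

\bibitem[CDSS25]{CDSS25} C. H. Cashen, P. Dani, K. Schreve and E. Stark. Conformal dimension bounds, Pontryagin sphere boundaries, and algebraic fibering of right-angled Coxeter groups. Preprint, 2025.

\bibitem[Dah03]{Dah03} F. Dahmani. Classifying spaces and boundaries for relatively hyperbolic groups. \emph{Proc. London Math. Soc.} 86 (2003).

\bibitem[Dav08]{Dav08} M. W. Davis. \emph{The geometry and topology of Coxeter groups}. Princeton University Press, 2008.

\bibitem[Die17]{Die17} R. Diestel. \emph{Graph theory}. 5th ed. Springer, 2017.

\bibitem[DLMR25]{DLMR25} S. Douba, G.-S. Lee, L. Marquis and L. Ruffoni. Convex cocompact groups in real hyperbolic spaces with limit set a Pontryagin sphere. Preprint, 2025.

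\bibitem[Dra99]{Dra99} A. N. Dranishnikov. Boundaries of Coxeter groups and simplicial complexes with given links. \emph{J. Pure Appl. Algebra} 137 (1999).

\bibitem[DT19]{DT19} R. J. Daverman and T. L. Thickstun. Degree-one, monotone self-maps of the Pontryagin surface are near-homeomorphisms. \emph{Pacific J. Math.} 303 (2019).

\bibitem[Eng78]{Eng78} R. Engelking. \emph{Dimension theory}. North-Holland, 1978.

\bibitem[Eps66]{Eps66} D. B. A. Epstein. Curves on $2$-manifolds and isotopies. \emph{Acta Math.} 115 (1966).

\bibitem[Fis03]{Fis03} H. Fischer. Boundaries of right-angled Coxeter groups with manifold nerves. \emph{Topology} 42 (2003).

\bibitem[FM10]{FM10} K. Fujiwara and J. F. Manning. CAT$(0)$ and CAT$(-1)$ fillings of hyperbolic manifolds. \emph{J. Differential Geom.} 85 (2010).

\bibitem[Jak91]{Jak91} W. Jakobsche. Homogeneous cohomology manifolds which are inverse limits. \emph{Fund. Math.} 137 (1991).

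\bibitem[JS26]{JS26} K. Jankiewicz and K. Schreve. Embedding complexes into pseudomanifolds. arXiv:2605.02887.

\bibitem[KhM98]{KhM98} O. Kharlampovich and A. Myasnikov. Hyperbolic groups and free constructions. \emph{Trans. Amer. Math. Soc.} 350 (1998).

\bibitem[KM25]{KM25} C. Kelln and J. F. Manning. Coning off totally geodesic boundary components of a hyperbolic manifold. Preprint, 2025.

\bibitem[MR26]{MR26} J. F. Manning and L. Ruffoni. Incubulable hyperbolic $3$-pseudomanifold groups. arXiv:2601.02655.

\bibitem[MRS92]{MRS92} W. J. R. Mitchell, D. Repov\v{s} and E. V. \v{S}\v{c}epin. On $1$-cycles and the finite dimensionality of homology $4$-manifolds. \emph{Topology} 31 (1992).

\bibitem[MS97]{MS97} L. Mosher and M. Sageev. Nonmanifold hyperbolic groups of high cohomological dimension. Preprint, 1997.

\bibitem[OAI26a]{OAI26a} OpenAI. A modulus proof of Cannon's conjecture. Preprint, 2026, github.com/openai/math.

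\bibitem[OAI26b]{OAI26b} OpenAI. A torsion-free hyperbolic group that is not residually finite. Preprint, 2026, github.com/openai/math.

\bibitem[OAI26c]{OAI26c} OpenAI. A finitely generated counterexample to the Eilenberg--Ganea conjecture. Preprint, 2026, github.com/openai/math.

\bibitem[ST26]{ST26} H. Sandhu and A. Thom. An example of a non-sofic hyperbolic group. arXiv:2610.24836.

\bibitem[\'Swi20]{Swi20} J. \'Swi\k{a}tkowski. Trees of manifolds as boundaries of spaces and groups. \emph{Geom. Topol.} 24 (2020). Numbering as in arXiv:1304.5067.

\bibitem[Why58]{Why58} G. T. Whyburn. Topological characterization of the Sierpi\'nski curve. \emph{Fund. Math.} 45 (1958).

\end{thebibliography}

\end{document}
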